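\documentclass{amsart}
\usepackage{amssymb}

\def\bR{\mathbf{R}}
\def\bZ{\mathbf{Z}}
\def\bB{\mathbf{B}}
\def\fK{\mathfrak{K}}
\def\fg{\mathfrak{g}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\de{\delta}
\def\eps{\epsilon}
\def\ka{\kappa}
\def\la{\langle}
\def\ra{\rangle}
\def\ls{\lesssim}
\def\dG{d\Gamma}
\def\one{\mathbf{1}}
\newcommand{\Op}{\operatorname{OP}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Coulomb Dynamics in the Mean-Field and Semiclassical Regime]{The Schr\"odinger Equation with Coulomb Interaction in the Mean-Field and Semiclassical Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the three-dimensional Vlasov--Poisson equation from the $N$-body Schr\"odinger equation on every bounded time interval, for smooth factorized mixed states and for both signs of the interaction. The limit is proved (1) for the exact Coulomb potential when $\hbar\ge N^{-2/3+\eps}$, which means that the Bohr radius exceeds the mean interparticle distance by a power of $N$, and (2) with no relation between $N$ and $\hbar$ if the potential is mollified at the scale $N^{-1/3+\eps}$. Both statements follow from one trace norm estimate for the mean-field limit, in which $\sqrt\hbar$ plays the role of a cutoff radius. The proof counts excitations with a weight given by a truncated quantum transport cost, and uses dispersion to control their creation and their collisions.
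\end{abstract}

\maketitle

\section{Introduction}

Consider $N$ quantum particles in $\bR^3$ with Hamiltonian
\begin{equation}\label{Ham}
\cH_N=\sum_{j=1}^N-\tfrac12\hbar^2\Delta_{x_j}+\frac1N\sum_{j<l}V(x_j-x_l)\,,\qquad V(x)=\pm\frac1{|x|}\,.
\end{equation}
For large $N$ and small $\hbar$, the distribution of one particle is expected to solve the Vlasov--Poisson equation
\begin{equation}\label{VP}
\partial_tf+\xi\cdot\nabla_xf-\nabla(V\star\rho_f)\cdot\nabla_\xi f=0\,,\qquad\rho_f=\int f\,d\xi\,.
\end{equation}
This is the diagonal arrow in the following diagram.

\begin{center}
\medskip
\begin{tabular}{ccc}
\fbox{\bf Schr\"odinger}&$\stackrel{N\to\infty}{\longrightarrow}$&\fbox{\bf Hartree}\\[3mm]
${\scriptstyle\hbar\to0}\downarrow$&$\searrow$&$\downarrow{\scriptstyle\hbar\to0}$\\[3mm]
\fbox{\bf Liouville}&$\stackrel{N\to\infty}{\longrightarrow}$&\fbox{\bf Vlasov--Poisson}
\end{tabular}
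\medskip
\end{center}

Golse and Paul \cite{GP}, continuing their work with Mouhot \cite{GMP}, justified this arrow for Lipschitz forces, with no relation between $N$ and $\hbar$. They singled out the Coulomb potential as the case of physical interest. They noted that their method should allow a cutoff radius of logarithmic size, and asked whether the algebraic cutoffs available in classical mechanics carry over to quantum dynamics.

Our main result, Theorem \ref{T-NH}, treats the Coulomb potential mollified at a scale $r\ge0$, the case $r=0$ being allowed. It establishes the upper arrow in trace norm under the condition
$$
\max(r,\sqrt\hbar)\ge N^{-1/3+\eps}\,.
$$
Theorem \ref{T-NV} deduces the diagonal arrow. For $r=0$ we obtain a derivation of \eqref{VP} without cutoff for $\hbar\ge N^{-2/3+\eps}$. For $r=N^{-1/3+\eps}$ we obtain a derivation that is uniform in $\hbar$. The latter is the quantum counterpart of the theorem of Lazarovici and Pickl \cite{LP}, and answers the question above at their cutoff.

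For fixed $\hbar$, the mean-field limit with Coulomb interaction is well understood \cite{EY,RS,KP}, but the constants in those works blow up as $\hbar\to0$. The right vertical arrow is also known \cite{LionsPaul,LS}. Joint limits for regular potentials go back to \cite{NS,Spohn}; see \cite{BPS} for fermions and \cite{GLW} for an entropy method. For the Coulomb potential, the joint limit was proved for monokinetic data in \cite{GP2} (see also \cite{CSZ}), and for fermions in \cite{PRSS} under an assumption on the Hartree--Fock solution. The closest earlier work is that of Chong, Lafleche and Saffirio \cite{CLS} on fermionic mixed states with $N^{-1/2}\ll\hbar\ls N^{-1/3}$. It treats the potentials $|x|^{-a}$ with $a<1/2$ locally in time, and the Coulomb potential on times of order $\sqrt\hbar$ or with a cutoff. Our theorem reaches the Coulomb singularity on arbitrary time intervals and goes below the threshold $\hbar=N^{-1/2}$. It does not impose Fermi statistics.

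In classical mechanics, the cutoff of \cite{LP} was lowered in \cite{FP}. The duality method \cite{BDJ} led to the Coulomb case in dimension two \cite{DJ} and, with vanishing noise, to sub-Coulomb forces in dimension three \cite{NN}. Very recently He and Lin \cite{HL1,HL2} proved the three-dimensional limit without cutoff on a short time interval. Their proof follows particle trajectories, and we do not use it.

The results are stated in the next section, together with an outline of the method and a discussion of what remains open.

\section{Main Results}

Fix an even function $\chi\in C_c^\infty(\bR^3)$, supported in the unit ball, with $0\le\chi\le1$ and $\chi=1$ near $0$. For $r\in[0,1]$ and $\hbar\in(0,1]$, set
$$
V_r(x)=\int\hat V(q)e^{iq\cdot x}dq\,,\qquad\hat V(q)=\pm\frac{\chi(rq)}{2\pi^2|q|^2}\,,\qquad\de=\max(r,\sqrt\hbar)\,.
$$
Thus $V_0=V$ is the Coulomb potential. We write $\|\cdot\|_1$ for the trace norm and $\la x\ra=(1+|x|^2)^{1/2}$.

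Let $\Op^W_\hbar$ denote Weyl quantization, and put $A_\hbar[g]=(2\pi\hbar)^{3/2}\Op^W_\hbar(g)$. The Hilbert--Schmidt norm of $A_\hbar[g]$ equals $\|g\|_{L^2(\bR^6)}$. The initial data are
\begin{equation}\label{Data}
f^{in}=(g^{in})^2\,,\qquad R^{in}=A_\hbar[g^{in}_\hbar]^2\,.
\end{equation}
Here $g^{in}\in C_c^\infty(\bR^6)$ and $g_\hbar^{in}$ are real and have $L^2$ norm $1$, the family $(g^{in}_\hbar)$ is bounded in the Schwartz space, and $\|g^{in}_\hbar-g^{in}\|_{L^2}=O(\hbar)$. For instance, $R^{in}$ can be the normalized square of the Weyl or of the T\"oplitz quantization of $g^{in}$.

For either sign, \eqref{VP} has a global smooth solution $f$ with datum $f^{in}$, compactly supported on bounded time intervals \cite{Pf,Sch}. We have $f=g^2$, where $g(t)\in C_c^\infty$ is the transport of $g^{in}$ by the characteristic flow. We fix $T>0$. All constants may depend on $T$, $\chi$, the data and the exponents $\eps,\eta$ below, but never on $N,\hbar,r$.

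\subsection{From the Hartree Equation to the Vlasov--Poisson Equation}

The Hartree equation is
\begin{equation}\label{Hartree}
i\hbar\partial_tR=[-\tfrac12\hbar^2\Delta+V_r\star\rho[R],R]\,,\qquad R(0)=R^{in}\,,
\end{equation}
where $\rho[R](x)=R(x,x)$. The following preliminary statement is in the spirit of \cite{LS,CLS}. We include its short proof.

\begin{Thm}\label{T-HV}
There is $\de_0>0$ such that, for $\de\le\de_0$, equation \eqref{Hartree} has a solution $R(t)=A_\hbar[g_\hbar(t)]^2$ on $[0,T]$, with $g_\hbar$ real and
$$
\|g_\hbar(t)\|_{H^s}\le C_s\quad\hbox{for all }s\,,\qquad\|g_\hbar(t)-g(t)\|_{L^2}\le C\de^2\,.
$$
\end{Thm}

\subsection{From the $N$-Body Schr\"odinger Equation to the Hartree Equation}

Let $\cH_N$ be given by \eqref{Ham} with $V_r$ in place of $V$. Let
$$
R_N(t)=e^{-it\cH_N/\hbar}(R^{in})^{\otimes N}e^{it\cH_N/\hbar}\,,
$$
and denote by $R_N^{\mathbf n}(t)$ its $n$-particle marginal.

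\begin{Thm}\label{T-NH}
For all $\eps,\eta>0$ there is $C$ such that, whenever $N^{-1/3+\eps}\le\de\le\de_0$,
$$
\|R_N^{\mathbf n}(t)-R(t)^{\otimes n}\|_1\le C\,\frac{\sqrt n\,N^\eta}{\sqrt{N\de^2}}\,,\qquad1\le n\le N\,,\quad0\le t\le T\,.
$$
\end{Thm}

\subsection{From the $N$-Body Schr\"odinger Equation to the Vlasov--Poisson Equation}

Let $|z\ra$ be the standard coherent state centered at $z\in\bR^6$. The Husimi transform of $R$ is $\widetilde W_\hbar[R](z)=(2\pi\hbar)^{-3}\la z|R|z\ra$, and similarly for $n$ particles.

\begin{Thm}\label{T-NV}
For each $\eps>0$ there is $C$ such that, whenever $\de\ge N^{-1/3+\eps}$,
$$
\big\|\widetilde W_\hbar[R_N^{\mathbf n}(t)]-f(t)^{\otimes n}\big\|_{L^1}\le Cn\big(N^{-1/6}+\de\big)\,,\qquad1\le n\le N\,,\quad0\le t\le T\,.
$$
In particular, the marginals converge to $f(t)^{\otimes n}$ as $N\to\infty$ and $\hbar\to0$ in each of the following cases:

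(1) $r=0$ and $\hbar\ge N^{-2/3+\eps}$;

(2) $r=N^{-1/3+\eps}$ with $\eps<1/3$, and $\hbar\to0$ at an arbitrary rate.
\end{Thm}

\subsection{Remarks}

The Bohr radius of \eqref{Ham} is $N\hbar^2$, and the interparticle distance is $N^{-1/3}$. Their ratio is the usual parameter $r_s=N^{-4/3}\hbar^{-2}$, and $N\hbar^{3/2}=r_s^{-3/4}$. Case (1) therefore covers the whole regime in which $r_s$ is polynomially small. By comparison, the condition $\hbar\gg N^{-1/2}$ asks that the Bohr radius exceed the size of the system.

We represent $R_N$ by its square root, regarded as a bosonic wave function in doubled variables $(x^+,x^-)$; related purifications are used in \cite{BJPSS,CLS}. We then study the excitations around a coherent state, as in \cite{Hepp,RS}. Heuristically, close encounters produce about $\log N$ excitations for which $x^+$ and $x^-$ are far apart. Each of them gives a phase of order $1/(N\hbar)$ to every other particle, and so produces about $1/(N\hbar^2)$ further excitations. Below $\hbar=N^{-1/2}$ the number of excitations should thus grow like a power of $N$. However, most of these secondary excitations are smooth in phase space.

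For $r<\sqrt\hbar$ we therefore give each excitation the weight
$$
\theta^2=\min\big(1,\,\hbar+\hbar^{-1}(|x^+-x^-|^2+|p^+-p^-|^2)\big)\,,
$$
a truncated form of the quantum transport cost of \cite{GMP,DPT}. The creation of excitations is controlled by a one-particle multiplier expressing phase mixing, akin to the commutator method for averaging lemmas \cite{JLT}. Their collisions are controlled by a two-particle Morawetz multiplier, built as in \cite{PV}. Morawetz multipliers were used for classical mean-field limits in \cite{NN}. The resulting inequality is nonlinear, and we close it with a bounded function of the counting operator. This replaces the stopped functional of \cite{LP}.

The exact Coulomb potential with $\hbar\ll N^{-2/3}$ is not covered. Our bound on collisions between two excitations carries the factor $1/(N\hbar^{3/2})$, which is then large. Also, as in \cite{GP}, indistinguishability means here that $R_N$ commutes with permutations. We do not treat states confined to the symmetric or antisymmetric subspace.

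\section{Proof of Theorem \ref{T-HV}}

\subsection{Step 1: Doubling the Variables.}

We identify a Hilbert--Schmidt operator with kernel $A(x^+,x^-)$ with the function
$$
u(x,y)=\hbar^{3/2}A(x^+,x^-)\,,\qquad x^\pm=x\pm\tfrac12\hbar y\,.
$$
This is a unitary map onto $\fK=L^2(\bR^3_x\times\bR^3_y)$. It sends $A_\hbar[g]$ to $(2\pi)^{-3/2}\int g(x,\xi)e^{i\xi\cdot y}d\xi$. Set
$$
k=-i\nabla_x\,,\qquad\ka=(1+|k|^2+|y|^2)^{1/2}\,,\qquad\|u\|_{(s)}=\|\ka^su\|\,.
$$
Then $\|u\|_{(s)}$ is the $H^s$ norm of the symbol. We often take the Fourier transform in $x$. Functions of $(k,y)$ then act by multiplication, and $e^{iq\cdot x}$ shifts $k$ by $q$.

The operator $\hbar^{-1}[-\frac12\hbar^2\Delta,\cdot\,]$ becomes
$$
\cT=-\nabla_x\cdot\nabla_y=\tfrac12\hbar(\Delta_{x^-}-\Delta_{x^+})\,,\qquad i[\cT,F(k,y)]=k\cdot\nabla_yF\,.
$$
Define
$$
C_q=e^{iq\cdot x}\cos(\tfrac12\hbar q\cdot y)\,,\qquad S_q=\frac{e^{iq\cdot x^+}-e^{iq\cdot x^-}}{i\hbar}=e^{iq\cdot x}\,\tfrac2\hbar\sin(\tfrac12\hbar q\cdot y)\,.
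$$
Note that $|S_q|\le\min(|q||y|,2/\hbar)$. For $\phi\in\fK$, let $\hat\rho(q)=\iint|\phi|^2e^{-iq\cdot x^+}dxdy$ and
$$
\bar w[\phi]=\frac{V_r\star\rho(x^+)-V_r\star\rho(x^-)}\hbar=i\int\hat V(q)\hat\rho(q)S_q\,dq\,.
$$
We solve
\begin{equation}\label{PurH}
i\partial_t\phi=(\cT+\bar w[\phi])\phi\,,\qquad\phi(0)=A_\hbar[g_\hbar^{in}]\,.
\end{equation}
As an operator, $\phi(t)$ is a unitary conjugate of $\phi(0)$. Hence it is self-adjoint, and its square solves \eqref{Hartree}.

\subsection{Step 2: Regularity and Stability.}

Bound $|\hat\rho|$ by the integral in $y$ of a convolution in $k$, and use $\|\phi\|_{L^2_yL^1_k}\ls\|\phi\|_{(2)}$. This gives
$$
\|\hat\rho\|_{L^\infty}\le\|\phi\|^2\,,\qquad\|\la q\ra^s\hat\rho\|_{L^2}\ls\|\phi\|_{(2)}\|\phi\|_{(s)}\,,\qquad\|\hat\rho\|_{L^1}\ls\|\phi\|_{(2)}^2\,.
$$
For fixed $\hbar$ and $s\ge3$, the nonlinearity is therefore locally Lipschitz for $\|\cdot\|_{(s)}$, and \eqref{PurH} has a local solution. The kernel of $[\ka^s,\bar w]$ is $O(|\hat\rho(q)||y|(\ka^{s-1}+\la q\ra^{s-1}))$, and $|k\cdot\nabla_y\ka^s|\le s\ka^s$. Hence, uniformly in $\hbar$ and $r$,
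\begin{equation}\label{Tame}
\tfrac d{dt}\|\phi\|_{(s)}\ls(1+\|\phi\|_{(3)}^2)\|\phi\|_{(s)}\,.
\end{equation}

The function $\phi^V=A_\hbar[g(t)]$ solves $i\partial_t\phi^V=(\cT+y\cdot\nabla V\star\rho_f)\phi^V$. Its density satisfies $|\hat\rho^V-\hat\rho_f|\ls\hbar\la q\ra^{-s}$ for all $s$, and mollification changes $\hat V$ by $O(r^2)$. By Taylor's formula, $\phi^V$ solves \eqref{PurH} up to an error $O(\de^2)$ in $\fK$. Moreover
$$
\|(\bar w[\phi]-\bar w[\phi^V])\phi^V\|\ls\big\||q|^{-1}(\hat\rho-\hat\rho^V)\big\|_{L^2}\|\phi^V\|_{(3)}\ls(1+\|\phi\|_{(3)})\|\phi-\phi^V\|\,,
$$
where we use the $L^\infty$ bound on $\hat\rho-\hat\rho^V$ for $|q|\le1$ and the $L^2$ bound for $|q|\ge1$.

As long as $\|\phi-\phi^V\|_{(3)}\le1$, Gronwall's lemma gives $\|\phi-\phi^V\|\ls\de^2$, and \eqref{Tame} gives $\|\phi\|_{(s)}\le C_s$. By interpolation, $\|\phi-\phi^V\|_{(3)}\ls\de$. For $\de\le\de_0$ the bound thus persists on $[0,T]$, which proves the theorem.

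The same stability estimate shows that the solutions of \eqref{PurH} for two radii $r\le b$ differ by $O(b^2)$ in $\fK$.

\section{Proof of Theorem \ref{T-NH}}

We may assume that $N$ is large. We set
$$
L=\log N\,,\qquad\alpha=\frac L{N\de^3}\,,\qquad\hbox{so that}\quad\alpha L^2\le N^{-2\eps}\,.
$$

\subsection{Step 1: Reduction to a Bounded Potential.}

Let $b=N^{-C_0}$, with $C_0\ge2$ a large absolute constant, and suppose that $r<b$. Then $\hbar=\de^2\ge N^{-2/3}$.

We have $|V_r|\ls|x|^{-1}$. By Hardy's inequality, the graph norm of $\cH_N$ is equivalent to the $H^2$ norm, with constants polynomial in $N$. Hence $Y(t)=e^{-it\cH_N/\hbar}A_\hbar[g^{in}_\hbar]^{\otimes N}$ is such that $(1-\Delta)Y(t)$ has Hilbert--Schmidt norm $O(N^C)$, with $C$ independent of $C_0$.

Since $\|V_r-V_b\|_{L^2}\ls b^{1/2}$ and $H^2(\bR^3)\subset L^\infty$, Duhamel's formula shows that replacing $r$ by $b$ changes $R_N=YY^*$ by $O(1/N)$ in trace norm, if $C_0$ is large. It changes $R^{\otimes n}$ by $O(Nb^2)$. We may therefore assume that
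$$
r\ge N^{-C_0}\,.
$$

\subsection{Step 2: the Fluctuation Dynamics.}

Let $\phi$ solve \eqref{PurH}, and write $z=(x,y)$ and $\bar w=\bar w[\phi]$. The operator $e^{-it\cH_N/\hbar}\phi(0)^{\otimes N}e^{it\cH_N/\hbar}$ corresponds to a symmetric unit vector $\Psi_N(t)\in\fK^{\otimes N}$. It evolves under $\sum_j\cT_j+N^{-1}\sum_{j<l}w_{jl}$, where
\begin{align*}
w_{12}=w(z_1,z_2)&=\frac{V_r(x_1^+-x_2^+)-V_r(x_1^--x_2^-)}\hbar\\
&=i\int\hat V(q)\big(S_q(z_1)C_{-q}(z_2)+C_q(z_1)S_{-q}(z_2)\big)dq\,.
\end{align*}
The function $w$ is real, bounded and symmetric. Since $\phi$ is self-adjoint, the two marginals of $|\phi|^2$ coincide, and $\int w(z,z')|\phi(z')|^2dz'=\bar w(z)$.

Let $\cF$ be the bosonic Fock space over $\fK$, with vacuum $\Omega$, operators $a,a^*$, number operator $\cN$ and Weyl operators $W$. Let $\mathbf H$ be the second quantization of the above generator, with the same coupling constant $1/N$ in all sectors. Set
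$$
\Xi(t)=e^{-it\mathbf H}W(\sqrt N\phi(0))\Omega\,,\qquad\xi(t)=W(\sqrt N\phi(t))^*\,\Xi(t)\,.
$$
Substituting $a+\sqrt N\phi$ for $a$ and using \eqref{PurH}, we find that $\xi(0)=\Omega$ and $i\partial_t\xi=\cG\xi$. Up to a scalar,
\begin{equation}\label{Gen}
\cG=\dG(\cT+\bar w)+\frac iN\int\hat V(q):\!\nu(S_q)\nu(C_{-q})\!:dq\,.
\end{equation}
The colons denote normal ordering, and, for a multiplication operator $D$,
$$
\nu(D)=\sqrt N\big(a(\bar D\phi)+a^*(D\phi)\big)+\dG(D)\,.
$$

The vector $\xi(t)$ belongs to $\cD=\bigcap_sD(\cN^s)$, and $\cG-\dG(\cT)$ is bounded relative to $(\cN+1)^2$. Each observable $O$ used below commutes with $\cN$, and both $O$ and $[\dG(\cT),O]$ are bounded by a power of $\cN+1$. Passing to the interaction picture of $\dG(\cT)$ justifies the identity $\frac d{dt}\la\xi,O\xi\ra=\la\xi,i[\cG,O]\xi\ra$.

\begin{Prop}\label{P-Main}
For each $\eta>0$ and $t\in[0,T]$, one has $\|\one_{\cN>N^\eta\de^{-2}}\,\xi(t)\|^2\ls N^{-2}$.
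\end{Prop}

This is proved in Section \ref{S-Coul} for $r<\sqrt\hbar$, and in Section \ref{S-Moll} for $r\ge\sqrt\hbar$.

\subsection{Step 3: Returning to $N$ Particles.}

Let $P$ be the orthogonal projection on $\phi(t)^\perp$. The operator $\dG(P)$ commutes with $W(\sqrt N\phi(t))$ and with $\cN$, and $\dG(P)\le\cN$. Hence Proposition \ref{P-Main} also holds with $\dG(P)$ and $\Xi(t)$ in place of $\cN$ and $\xi(t)$.

The $N$-particle component of $\Xi(t)$ is $c_N\Psi_N(t)$, where $c_N^2=e^{-N}N^N/N!\gtrsim N^{-1/2}$. Therefore
$$
\la\Psi_N,P_1\Psi_N\ra\ls\frac{N^\eta}{N\de^2}+N^{-3/2}\,.
$$
The trace distance between $|\phi\ra\la\phi|^{\otimes n}$ and the $n$-particle marginal of $|\Psi_N\ra\la\Psi_N|$ is at most $2(n\la\Psi_N,P_1\Psi_N\ra)^{1/2}$. Taking the partial trace in the variables $x^-$ turns these two operators into $R^{\otimes n}$ and $R_N^{\mathbf n}$. This proves Theorem \ref{T-NH}.

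\subsection{Step 4: Tools for the Proof of Proposition \ref{P-Main}.}

Set
$$
\theta_q=\min(1,\de\la q\ra)\,,\qquad Q_q=\min(\la q\ra,1/\hbar)\,,\qquad\fg(k,y)=1+Q_k\la y\ra^{-5}\,.
$$
Then $|S_q|\le2Q_q\la y\ra$. For $p\in\bZ^3$, let $I_p$ be the unit cube centered at $p$, and let $v_p=\int_{I_p}|\hat V|\ls\la p\ra^{-2}$. Since $\max(r,\hbar)\ge1/N$, we have
\begin{equation}\label{Log}
\sum_pQ_pv_p^2\ls L\,,\qquad\sup_pQ_pv_p^2\ls1\,.
\end{equation}

\begin{Lem}\label{L-Mix}
The function $\sigma(k,y)=k\cdot y/(\ka\la\hbar\ka\ra\la y\ra)$ satisfies
$$
|\sigma|\le1\,,\qquad|\partial_k^\beta\sigma|\ls\ka^{-|\beta|}\,,\qquad\tfrac12\fg-4\le k\cdot\nabla_y\sigma\ls1/\hbar\,.
$$
\end{Lem}

\begin{proof}
The first two bounds are clear. With $h(\ka)=1/(\ka\la\hbar\ka\ra)$, one has
$$
k\cdot\nabla_y\sigma=h(\ka)\Big(\frac{|k|^2}{\la y\ra}-\frac{(k\cdot y)^2}{\la y\ra^3}\Big)+h'(\ka)\frac{(k\cdot y)^2}{\ka\la y\ra}\,.
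$$
The last term lies in $[-2,0]$, because $-2\ka^{-2}\le h'\le0$. The first term lies between $h\la k\ra^2\la y\ra^{-3}-1$ and $1/\hbar$. Finally $\ka\le\la k\ra\la y\ra$ gives $h\la k\ra^2\ge Q_k\la y\ra^{-2}/\sqrt2$.
\end{proof}

A \emph{profile} is a family of functions $\phi_q$ such that
$$
|\phi_q(k,y)|\ls(\la k-q\ra\la y\ra)^s|\phi(t,k-q,y)|
$$
for some fixed $s$. The families $C_q\phi$ and $S_q\phi/Q_q$ are profiles. For $\zeta\in\cD$, we let $A_p(\zeta)$ be the supremum of $\|a(\phi_{\pm q})\zeta\|$ over $q\in I_p$ and over the finitely many profiles in use.

\begin{Lem}\label{L-Orth}
Let $\vartheta(k,y)>0$ be even in $k$. Assume that $\vartheta(k,y)/\vartheta(p,0)$ and its inverse are $O((\la k-p\ra\la y\ra)^s)$ for some $s$. Then, for each profile and each Hilbert space valued function $u$,
\begin{align}
\Big\|\vartheta\int\phi_q\otimes u(q)\,dq\Big\|^2&\ls\sum_p\vartheta(p,0)^2\Big(\int_{I_p}\|u(q)\|dq\Big)^2,\label{O1}\\
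\sum_p\vartheta(p,0)^2A_p(\zeta)^2&\ls\la\zeta,\dG(\vartheta^2)\zeta\ra\,.\label{O2}
\end{align}
\end{Lem}

\begin{proof}
Split $\phi_q$ into pieces $\phi_q^{p'}$ on which $k-q\in I_{p'}$. For $q\in I_p$, such a piece is supported in $|k-p-p'|\le2$. By Theorem \ref{T-HV},
$$
\|\vartheta^{\pm1}\phi_q^{p'}\|\ls\vartheta(p,0)^{\pm1}\la p'\ra^{-4}\,.
$$
For fixed $p'$, the supports have bounded overlap as $p$ varies. Moreover
$$
\|a(u)\zeta\|^2\le\|\vartheta^{-1}u\|^2\la\zeta,\dG(\vartheta^2\one_{\operatorname{supp}u})\zeta\ra\,.
$$
Both inequalities thus hold for each $p'$ with a factor $\la p'\ra^{-8}$. We sum over $p'$ by Minkowski's inequality.
\end{proof}

Finally, let $\theta$ be a positive function of $(k,y)$. The identity $\dG(D)^*\dG(D)=\dG(D^*D)+\sum_{j\ne l}D_j^*D_l$ gives
\begin{equation}\label{dG}
\|\dG(D)\zeta\|^2\le\|D\theta^{-1}\|^2\la\zeta,\dG(\theta^2)\zeta\ra+\|\theta^{-1}D\theta^{-1}\|^2\la\zeta,:\!\dG(\theta^2)^2\!:\zeta\ra\,.
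\end{equation}

\section{Proof of Proposition \ref{P-Main}: the Case $r<\sqrt\hbar$}\label{S-Coul}

In this section $\hbar=\de^2$. We fix an integer $K\ge2$ with $\eps K\ge C_0+3$ and $2/K<\eta$. Constants may depend on $K$.

\subsection{Step 1: the Weight.}

Set
$$
\theta=\min(1,\de\ka)\,,\qquad s=\frac{\one_{\de\ka\le1}}{\de\ka}\,,\qquad\Gamma_q=\frac{Q_q}{\de\theta_q}\,.
$$
Then $\theta^{-1}\le1+s$ and $\|s\|_{L^2(dk)}\ls\de^{-3/2}$. Also $\Gamma_q\ge\de^{-2}$.

\begin{Lem}\label{L-Theta}
One has

(a) $\|[S_q,\theta]\theta^{-1}\|\ls|q|^2$ and $\|[S_q,\theta]\theta^{-1}\|+Q_q\|[C_q,\theta]\theta^{-1}\|\ls\de^{-1}\theta_qQ_q$;

(b) $\|\theta^{-1}S_q\theta^{-1}\|+Q_q\|\theta^{-1}C_q\theta^{-1}\|\ls\Gamma_q$;

(c) $\|\theta_2^{-1}[w_{12},\theta_1]\theta_1^{-1}\theta_2^{-1}\|\ls\de^{-3}$, where indices refer to particles.
\end{Lem}

\begin{proof}
A prime denotes the value after $k$ has been shifted by $\pm q$. We have
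$$
|\theta'-\theta|\le\min(1,\de|q|)\,,\qquad\max(\theta,\theta')\ge\tfrac12\theta_q\,.
$$
If $\la y\ra\ge1/\de$, then $\theta=\theta'=1$. Otherwise $\min(\theta,\theta')\ge\de\la y\ra$. Together with $|S_q|\le\min(|q||y|,2/\hbar)$, these facts give (a) and (b).

The operator in (c) preserves $y_1,y_2$ and $k_1+k_2$. We fix these variables and bound the Hilbert--Schmidt norm of the kernel in $(k_1,q)$. The kernel vanishes unless $\la y_1\ra\le1/\de$, and
$$
|\theta_1'-\theta_1|/\theta_1\le\min(1,\de|q|)(s_1+s_1')\,.
$$

If $\la y_2\ra\ge1/\de$, the kernel is $O(\hbar^{-1}|q|^{-2}\min(1,\de|q|)(s_1+s_1'))$. Its norm is $O(\de^{-2}\de^{1/2}\de^{-3/2})=O(\de^{-3})$.

Otherwise $Y=\max(\la y_1\ra,\la y_2\ra)\le1/\de$. Since $1/(\theta_2\theta_2')\ls\theta_q^{-1}(1+s_2+s_2')$, the kernel is bounded by a constant times
$$
u(q)(s_1+s_1')(1+s_2+s_2')\,,\qquad u(q)=|q|^{-2}\min(|q|Y,1/\hbar)\,.
$$
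Here $\|u\|_{L^2}^2\ls Y\de^{-2}$. By symmetry it suffices to consider the three terms containing $s_1$. We use the bound
\begin{equation}\label{Conv}
\int\frac{dk}{|k-k_0|^2(Y^2+|k|^2)}\ls\frac1Y\,,\qquad k_0\in\bR^3\,.
\end{equation}
The squared norm of $us_1$ is $O(Y\de^{-2}\de^{-3})$. By \eqref{Conv}, that of $us_1s_2$ is $O(Y\de^{-2}\de^{-4}Y^{-1})$.

For $us_1s_2'$, use $u\le Y/|q|$ and take $k_1,k_2'$ as variables. Integrate first, by \eqref{Conv}, in the variable of a particle with $\la y\ra=Y$, and then in the other one. The squared norm is $O(Y^2\cdot\de^{-2}Y^{-1}\cdot\de^{-3})$. All three quantities are $O(\de^{-6})$.
\end{proof}

\subsection{Step 2: the Multipliers.}

Set
$$
\varpi^\pm_{jl}=\frac\de{|x_j^\pm-x_l^\pm|+r}\,.
$$
We use the weighted multiplier theorem \cite{KW}: if $|\partial^\beta m(k)|\ls|k|^{-|\beta|}$ for $|\beta|\le3$, then $m(-i\nabla)$ is bounded on $L^2(\bR^3,\omega\,dx)$ for each $A_2$ weight $\omega$, with a norm controlled by the $A_2$ constant. The weights $(|x-x_0|+r)^{-1}$ belong to $A_2$ uniformly in $x_0$ and $r$.

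\begin{Lem}\label{L-Mor}
There is a self-adjoint operator $M$ on $\fK\otimes\fK$ with $\|M\|\ls1$, having a bounded commutator with $\cT_1+\cT_2$, such that
$$
i[\cT_1+\cT_2,M]\le C-cL^{-1}(\varpi_{12}^++\varpi_{12}^-)\,,\qquad\|[S_q(z_1)+S_q(z_2),M]\|\ls\min(|q|^2,1/\hbar)\,.
$$
Moreover $M=M^++M^-$, where $M^\pm$ acts on the variable $x_1^\pm-x_2^\pm$ only. For $j\in\{1,2\}$ and any $l\ne j$,
$$
\|\fg_j^{1/2}M^\pm\|+\|(\varpi^\pm_{jl})^{1/2}M^\pm\|\ls1\,.
$$
\end{Lem}

\begin{proof}
Let $\varrho=(x_1^+-x_2^+)/\de$, $\Pi=-i\nabla_\varrho$ and $\beta=r/\de\in[N^{-C_0},1]$. Since $\hbar=\de^2$, the operator $\cT_1+\cT_2-\Pi^2$ commutes with $\varrho$ and $\Pi$. Take a smooth function $\chi_1$, equal to $1$ for $|\varrho|\le1$ and supported in $|\varrho|\le2$. Set
$$
h(\varrho)=\frac{\chi_1(\varrho)}L\int_\beta^2(|\varrho|^2+\tau^2)^{1/2}\frac{d\tau}\tau\,,\qquad M^+=-\la\Pi\ra^{-1}(\nabla h\cdot\Pi+\Pi\cdot\nabla h)\la\Pi\ra^{-1}\,.
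$$
We have $|\nabla h|\ls1$ and $|\Delta h|\ls1/|\varrho|$. By Hardy's inequality, $\|\la\Pi\ra M^+\|\ls1$. The operator $|\varrho|^2\la\Pi\ra^{-1}\la\varrho\ra^{-2}$ is bounded and $h$ has compact support, so that also $\||\varrho|^2M^+\|\ls1$.

The Hessian of $(|\varrho|^2+\tau^2)^{1/2}$ is at least $\tau^2(|\varrho|^2+\tau^2)^{-3/2}$, and its bi-Laplacian is $-15\tau^4(|\varrho|^2+\tau^2)^{-7/2}$. On $|\varrho|\le1$ we thus have
$$
\nabla^2h\gtrsim L^{-1}(|\varrho|+\beta)^{-1}=L^{-1}\varpi^+_{12}\,,\qquad\Delta^2h\le0\,.
$$
For $|\varrho|\ge1$, the derivatives of $h$ are $O(1)$. With $v=\la\Pi\ra^{-1}u$, it follows that
$$
\la u,i[\Pi^2,M^+]u\ra=-\la v,(4\Pi\cdot\nabla^2h\,\Pi-\Delta^2h)v\ra\le C\|u\|^2-cL^{-1}\|(\varpi_{12}^+)^{1/2}\Pi v\|^2\,.
$$
This commutator is bounded, since $h$ is smooth. Now $u=\Pi\la\Pi\ra^{-1}\cdot\Pi v+\la\Pi\ra^{-1}v$. The multiplier theorem and Hardy's inequality give
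$$
\|(\varpi_{12}^+)^{1/2}u\|\ls\|(\varpi_{12}^+)^{1/2}\Pi v\|+\|u\|\,.
$$
We define $M^-$ in the same way in the variable $x_1^--x_2^-$, with the opposite sign. This proves the first inequality.

The sum $e^{iq\cdot x_1^+}+e^{iq\cdot x_2^+}$ equals $\cos(\de q\cdot\varrho/2)$ times a bounded function commuting with $M^+$. Its commutator with $M^+$ is therefore $O(\min(1,\de^2|q|^2))$. Dividing by $\hbar$ gives the second inequality.

Finally, $\fg_j\le1+\hbar^{-1}|y_j|^{-2}$. With the other variables fixed, both $\hbar^{-1}|y_j|^{-2}$ and $\varpi_{jl}^+$ are $O(1+|\varrho-\varrho_0|^{-2})$ for a suitable $\varrho_0$. The last bound follows from Hardy's inequality and $\|\la\Pi\ra M^+\|\ls1$.
\end{proof}

Let $\gamma>0$ be a small constant, depending on $K$, and let $\mu=1-\gamma\sigma$. Define operators on $\fK^{\otimes n}$, for $n\le K$, by
$$
\bB_1=\mu\,,\qquad\bB_n=(\mu_1\mu_2+\gamma M_{12})\mu_3\cdots\mu_n\quad(n\ge2)\,.
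$$
Then $\|\bB_n-I\|\ls\gamma$, and we require $\frac12\le\bB_n\le2$. Lemmas \ref{L-Mix} and \ref{L-Mor} give
\begin{align}
i\Big[\sum_j\cT_j,\bB_n\Big]&\le C-c\gamma\big(\fg_1+L^{-1}(\varpi_{12}^++\varpi_{12}^-)\big)\,,\label{B1}\\
\Big\|\Big[\sum_jS_q(z_j),\bB_n\Big]\Big\|&\ls\min(|q|^2,1/\hbar)\,,\label{B2}\\
\|\fg_j^{1/2}\bB_nu\|&\ls\|\fg_j^{1/2}u\|\,,\label{B3}\\
\|(\varpi_{jl}^\pm)^{1/2}\bB_nu\|&\ls\|(\varpi_{jl}^\pm)^{1/2}u\|+\|u\|\,,\qquad j<l\le n+1\,.\label{B4}
\end{align}
The terms $\varpi_{12}^\pm$ are absent from \eqref{B1} when $n=1$. In \eqref{B1}, each differentiated factor is multiplied by a positive operator, bounded above and below, with which it commutes. In \eqref{B2} we use $|S_q||\sigma'-\sigma|\ls\min(|q|^2,1/\hbar)$. In \eqref{B4} we apply the multiplier theorem to $\mu$ for fixed $y$, and note that $M^\mp$ commutes with $\varpi_{jl}^\pm$.

\subsection{Step 3: a Hierarchy for the Excitations.}

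For $\zeta\in\cD$, define the following vectors of $\fK^{\otimes n}\otimes\cF$:
$$
\zeta_n(z_1,\ldots,z_n)=a(z_1)\cdots a(z_n)\zeta\,,\qquad\Theta_n=\theta^{\otimes n}\zeta_n\,.
$$
They are symmetric in $z_1,\ldots,z_n$. Set
$$
m_n=\|\Theta_n\|^2\,,\qquad G_n=\|\fg_1^{1/2}\Theta_n\|^2\ge m_n\,,\qquad X_n=\sum_\pm\|(\varpi_{12}^\pm)^{1/2}\Theta_n\|^2\,,
$$
with $m_{-1}=X_1=0$. Let $B_n=\theta^{\otimes n}\bB_n\theta^{\otimes n}$, and define the operator $\cL_n$ on $\cF$ by
$$
\la\zeta,\cL_n\zeta\ra=\la\zeta_n,B_n\zeta_n\ra=\la\Theta_n,\bB_n\Theta_n\ra\,,\qquad\cL_0=I\,.
$$

The fluctuating potential is
$$
U(z)=\frac iN\int\hat V(q)\big(S_q(z)\nu(C_{-q})+C_q(z)\nu(S_{-q})\big)dq\,.
$$
With $b(z)=a(z)+\sqrt N\phi(z)$, the commutation relations give
$$
[a(z),\cG]=(\cT+\bar w)a(z)+U(z)b(z)\,,\qquad[a(z'),U(z)]=N^{-1}w(z,z')b(z')\,.
$$
By induction on $n$,
\begin{equation}\label{Hier}
(\cG\zeta)_n=\Big(\cG+\sum_j(\cT_j+\bar w_j)+\sum_jU(z_j)+\frac1N\sum_{j<l}w_{jl}\Big)\zeta_n+\sum_jF_j\,.
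\end{equation}
The source terms are
\begin{align*}
F_j&=i\int\hat V(q)\big((S_q\phi)(z_j)\,u_j(C_{-q})+(C_q\phi)(z_j)\,u_j(S_{-q})\big)dq\,,\\
u_j(D)&=N^{-1/2}\nu(D)\zeta_{n-1}+\sum_{l\ne j}\big(N^{-1/2}D(z_l)\zeta_{n-1}+\tfrac12(D\phi)(z_l)\zeta_{n-2}\big)\,.
\end{align*}
Here $\zeta_{n-1}$ omits the variable $z_j$, and $\zeta_{n-2}$ omits $z_j$ and $z_l$.

\subsection{Step 4: a Differential Inequality for $\cL_n$.}

\begin{Prop}\label{P-Diff}
For $1\le n\le K$ and $\zeta\in\cD$,
\begin{align*}
\la\zeta,i[\cG,\cL_n]\zeta\ra\le{}&-c(G_n+L^{-1}X_n)+Cm_n+CL(m_{n-1}+m_{n-2})\\
&+C\alpha(G_{n+1}+X_{n+1})\,.
\end{align*}
\end{Prop}

We pair \eqref{Hier} with $B_n\zeta_n$. The first term drops out, because $\cG$ acts on the factor $\cF$. The commutators are computed by the following identity, in which $\theta$ stands for $\theta^{\otimes n}$:
\begin{equation}\label{Leib}
\theta^{-1}[O,B_n]\theta^{-1}=[O,\bB_n]+\theta^{-1}[O,\theta]\bB_n+\bB_n[O,\theta]\theta^{-1}\,.
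\end{equation}

\subsubsection{Transport}

We have $|k\cdot\nabla_y\theta|\le\theta$ and $\int|\hat V\hat\rho||q|^2dq\ls1$. By \eqref{B1}, \eqref{B2} and Lemma \ref{L-Theta}(a), the terms $\cT_j+\bar w_j$ contribute at most
\begin{equation}\label{Gain}
Cm_n-2c(G_n+L^{-1}X_n)\,.
\end{equation}

\subsubsection{The part of $U$ that is linear in $a$ and $a^*$}

The creation part is the adjoint of the annihilation part, so it suffices to bound the latter. By Lemma \ref{L-Theta}(a), \eqref{B2} and the trivial bound $\|[C_q,\bB_n]\|\ls1$, the operator \eqref{Leib} has norm $O(\de^{-1}\theta_qQ_q)$, both for $O=\sum_jS_q(z_j)$ and for $O=Q_q\sum_jC_q(z_j)$. The contribution is thus at most
$$
\frac{Cm_n^{1/2}}{\sqrt N\de}\sum_pv_p\theta_pQ_pA_p(\Theta_n)\ls\Big(\frac L{N\de^2}\Big)^{1/2}m_n^{1/2}G_{n+1}^{1/2}\le m_n+\alpha G_{n+1}\,.
$$
We have used \eqref{Log}, and \eqref{O2} with $\vartheta=\theta\fg^{1/2}$.

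\subsubsection{Collisions}

The remaining part of $U$ is $N^{-1}\dG(w(z,\cdot))$. Its contribution is
\begin{equation}\label{Coll}
\frac1N\Big\la\zeta_{n+1},i\Big[\sum_{j\le n}w_{j,n+1},B_n\Big]\zeta_{n+1}\Big\ra\,.
\end{equation}
By Lemma \ref{L-Theta}(c), the last two terms of \eqref{Leib} contribute $O(m_{n+1}/(N\de^3))$. It remains to bound the quadratic form of
\begin{equation}\label{Flip}
\theta_{n+1}^{-1}\Big[\sum_{j\le n}w_{j,n+1},\bB_n\Big]\theta_{n+1}^{-1}
\end{equation}
at $\Theta_{n+1}$.

Split $V_r=V_>+V_<$, with $\hat V_>=\hat V/(1+\de^2|q|^2)$. Then $V_<$ is the mollification of $\pm e^{-|x|/\de}/|x|$, so that
$$
\|V_>\|_{L^\infty}\ls\de^{-1}\,,\qquad\|V_<\|_{L^1}\ls\de^2\,,\qquad|V_<(x)|\ls(|x|+r)^{-1}\,.
$$

\emph{Long range part.} By Lemma \ref{L-Theta}(b), the terms of \eqref{Flip} with $S_{-q}$ on particle $n+1$ have total norm $O(\int|\hat V_>|\Gamma_q\,dq)=O(L\de^{-3})$.

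The terms with $C_{-q}$ on that particle form an integral operator in $k_{n+1}$, with an operator valued kernel. By \eqref{B2}, the norm of this kernel is at most a constant times
$$
(1+s(k,y))\,u(k-k')\,(1+s(k',y))\,,\qquad u(q)=\la\de q\ra^{-4}\,.
$$
The operator therefore has norm $O(\|u\|_{L^1}+\|u\|_{L^2}\|s\|_{L^2}+\|u\|_{L^\infty}\|s\|_{L^2}^2)=O(\de^{-3})$.

\emph{Short range part.} Here we do not use the commutator structure. Let $Z=|V_<(x_j^\pm-x_{n+1}^\pm)|^{1/2}$. A Hilbert--Schmidt estimate in $x_{n+1}$ gives
$$
\|Z(\theta_{n+1}^{-1}-1)\|\ls\|V_<\|_{L^1}^{1/2}\|s\|_{L^2}\ls\de^{-1/2}\,.
$$
Since $Z^2\ls\de^{-1}\varpi^\pm_{j,n+1}$, we infer from \eqref{B4} that
$$
\hbar^{-1}\|Z\theta_{n+1}^{-1}\Theta_{n+1}\|\,\|Z\theta_{n+1}^{-1}\bB_n\Theta_{n+1}\|\ls\de^{-3}(m_{n+1}+X_{n+1})\,.
$$
Altogether, \eqref{Coll} is $O(\alpha(m_{n+1}+X_{n+1}))$.

The terms $N^{-1}w_{jl}$ with $j<l\le n$ are simpler, because both particles carry the weight $\theta$. Lemma \ref{L-Theta}(c) handles the commutators with $\theta_j$ and $\theta_l$. The bound on $\|V_>\|_{L^\infty}$ and \eqref{B4} handle the commutator with $\bB_n$. These terms contribute $O(\alpha(m_n+X_n))$.

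\subsubsection{Sources}

By \eqref{B3},
$$
|\la B_n\zeta_n,F_j\ra|\ls G_n^{1/2}\|\fg_j^{-1/2}\theta^{\otimes n}F_j\|\,.
$$
Let $q\in I_p$, and let $D$ be $Q_qC_{-q}$ or $S_{-q}$. We use the bound $\|a^*(u)\zeta\|\le\|u\|\|\zeta\|+\|a(u)\zeta\|$, the inequality \eqref{dG}, Lemma \ref{L-Theta}(b) and $\theta\le1$. They give
\begin{align*}
\|\theta^{\otimes(n-1)}u_j(D)\|^2\ls{}&Q_p^2(m_{n-1}+m_{n-2})+Q_p^2A_p(\Theta_{n-1})^2\\
&+N^{-1}\Gamma_p^2(m_{n-1}+m_n+m_{n+1})\,.
\end{align*}
By \eqref{O1} with $\vartheta=\theta\fg^{-1/2}$, the quantity $\|\fg_j^{-1/2}\theta^{\otimes n}F_j\|^2$ is bounded by the sum over $p$ of this expression, multiplied by $C\theta_p^2Q_p^{-1}v_p^2$. Now apply \eqref{Log}, the identity $\theta_p\Gamma_p=Q_p/\de$, and \eqref{O2} with $\vartheta=\theta$. We obtain
$$
\|\fg_j^{-1/2}\theta^{\otimes n}F_j\|^2\ls L(m_{n-1}+m_{n-2})+m_n+\alpha m_{n+1}\,.
$$

By Young's inequality, the sources are absorbed by half of the negative term in \eqref{Gain}. The same holds for the term $C\alpha X_n$, since $\alpha L\to0$. This proves Proposition \ref{P-Diff}.

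\subsection{Step 5: Conclusion.}

Set
$$
\Lambda=\dG(\theta^2)\,,\qquad E=(1+\Lambda/L)^K\,,\qquad\cL=\sum_{n=0}^KL^{-n}\cL_n\,.
$$

\begin{Lem}\label{L-Comp}
If $\gamma$ is small enough, then $E\ls\cL$ and $E^2\ls\cL^2$.
\end{Lem}

\begin{proof}
Let $\cL^0=\sum_{n\le K}L^{-n}:\!\Lambda^n\!:$. This operator and $E$ act by multiplication in the variables $(k_j,y_j)$. Since $\theta\le1$, one has $(\Lambda-n)_+^n\le\ :\!\Lambda^n\!:\ \le\Lambda^n$. Hence $\cL^0$ is comparable to $E$ pointwise. The first claim follows from $\bB_n\ge\frac12$.

For the second, let $\Lambda$ act on the factor $\cF$ of $\Theta_n$, where it commutes with $\bB_n$. Using $\theta\le1$ again, we get
$$
\|(\Lambda+n)^{-n/2}\Theta_n\|\le\|\zeta\|\,,\qquad\|(\Lambda+n)^{n/2}\Theta_n\|\le\|(\Lambda+n)^n\zeta\|\,.
$$
By duality, $\|(\cL_n-:\!\Lambda^n\!:)\zeta\|\le\|\bB_n-I\|\,\|(\Lambda+n)^n\zeta\|$. Therefore $\|(\cL-\cL^0)\zeta\|\ls\gamma\|E\zeta\|$, and $\|\cL\zeta\|\gtrsim\|E\zeta\|$ for small $\gamma$.
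\end{proof}

Multiply the inequality of Proposition \ref{P-Diff} by $L^{-n}$ and sum over $n$. Since $\alpha L^2\to0$, the last term at level $n<K$ is absorbed by half of the negative term at level $n+1$.

At the top level we have
$$
G_{K+1}+X_{K+1}=\la\Theta_K,(\fg_1+\varpi_{12}^++\varpi_{12}^-)\Lambda\Theta_K\ra\,,
$$
where $\Lambda$ acts on $\cF$. For large $N$,
$$
C\alpha L\Lambda\le N^{-\eps}\Lambda/L\le\tfrac12c+C'(N^{-\eps}\Lambda/L)^K\,.
$$
The constant part is absorbed by the rest of the negative term at level $K$. For the other part we use $\fg+\varpi^\pm\ls N^{C_0}$ and $\la\Theta_K,\Lambda^K\Theta_K\ra\le\la\zeta,\Lambda^{2K}\zeta\ra$. It contributes $O(N^{C_0-\eps K}\la\zeta,E^2\zeta\ra)$. By Lemma \ref{L-Comp} and the choice of $K$, we obtain, as forms on $\cD$,
\begin{equation}\label{Ricc}
i[\cG,\cL]\le C\cL+N^{-2}\cL^2\,.
\end{equation}

The resolvent $J=(N^2+\cL)^{-1}$ commutes with $\cN$, and so preserves $\cD$. Since $\cL J=I-N^2J$, inequality \eqref{Ricc} gives
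$$
\frac d{dt}\la\xi,\cL J\xi\ra=N^2\la J\xi,i[\cG,\cL]J\xi\ra\le(C+1)\la\xi,\cL J\xi\ra\,.
$$
The initial value is $1/(N^2+1)$. Hence $\la\xi,\cL J\xi\ra\ls N^{-2}$ on $[0,T]$.

The function $u\mapsto u/(N^2+u)$ is operator monotone, and $\cL\gtrsim E$. It follows that $\|\one_{E\ge N^2}\,\xi\|^2\ls N^{-2}$. On the complementary subspace,
$$
\de^2\cN\le\Lambda\le LN^{2/K}\le N^\eta\,.
$$
This proves Proposition \ref{P-Main} for $r<\sqrt\hbar$.

\section{Proof of Proposition \ref{P-Main}: the Case $r\ge\sqrt\hbar$}\label{S-Moll}

Now $\de=r$, and $\hat V$ is supported in $|q|\le1/\de$. On this set, $\theta_q\simeq\de\la q\ra$ and $Q_q\simeq\la q\ra$. The bound $|S_q|\le2/\hbar$ is no longer useful, so we do not truncate the weight. No Morawetz multiplier is needed.

\subsection{Step 1: the Counting Functional.}

Fix $K$ with $\eps K\ge2$ and $2/K<\eta$. In this section we set
$$
\theta=\de\ka\,,\qquad\lambda=\theta^2(1-\tfrac12\sigma)\,,\qquad\Lambda=\dG(\lambda)\,,
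$$
$$
E(u)=(1+u/L)^K\,,\qquad F=\frac E{N^2+E}\,.
$$
Regard $\xi$ as a function of finite lists of points $(k,y)$, and put $\zeta=F'(\Lambda)^{1/2}|\xi|$. Define $m_1$, $m_2$ and $G_1$ from $\zeta$ as in Section \ref{S-Coul}, with the present weight $\theta$. By Lemma \ref{L-Mix},
\begin{equation}\label{Kin}
\la\xi,i[\dG(\cT),F(\Lambda)]\xi\ra=\la\zeta,\dG(k\cdot\nabla_y\lambda)\zeta\ra\le Cm_1-\tfrac14G_1\,.
\end{equation}
This commutator is bounded for fixed $\hbar$, because $uF'(u)$ is bounded.

Each factor $\nu$ in \eqref{Gen} acts in one of two ways. A \emph{leg} creates or annihilates a point, with amplitude $\sqrt N$ times a profile. A \emph{jump} moves a point from $k$ to $k\pm q$. The factors $S$ and $C$ together contribute at most $|q|(\la y_1\ra+\la y_2\ra)$, where $y_1,y_2$ belong to the two points involved.

A leg changes $\Lambda$ by
$$
\lambda(k,y)\ls\theta_q^2(\la k\mp q\ra\la y\ra)^2\,.
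$$
A jump changes it by
\begin{equation}\label{Jump}
|\lambda'-\lambda|\ls\de^2|q|(\ka+\ka')\ls\frac{\theta\theta'|q|}{\min(\ka,\ka')}\,.
\end{equation}
In particular, a jump changes $\Lambda^{1/2}$ by $O(1)$.

Since $|F''(u)|\ls F'(u)/(L+u)$, two lists connected by a term of $\cG-\dG(\cT)$ satisfy
$$
|F(\Lambda)-F(\Lambda')|\ls|\Lambda-\Lambda'|\,F'(\Lambda)^{1/2}F'(\Lambda')^{1/2}\,,
$$
up to powers of $\la k\mp q\ra\la y\ra$ for the legs. We absorb these powers into the profiles. The commutator of each term with $F(\Lambda)$ is therefore bounded by the form at $\zeta$ whose kernel is the modulus of the kernel of that term, multiplied by $|\Lambda-\Lambda'|$.

\subsection{Step 2: Estimating the Interaction.}

By \eqref{Jump}, the term $\dG(\bar w)$ contributes $O(m_1\int|\hat V\hat\rho||q|^2dq)=O(m_1)$.

For the other terms, we bound $|\Lambda-\Lambda'|$ by the sum of the changes due to the two factors. We treat one change at a time, and call the corresponding factor the first one. Taking adjoints does not affect the forms, so we may assume that any one chosen leg is an annihilation. There are four cases.

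\emph{Two legs.} By \eqref{Log} and \eqref{O2}, the contribution is at most
$$
C\sum_pv_pQ_p\theta_p^2A_p(\zeta)\big(\|\zeta\|+A_p(\zeta)\big)\ls G_1^{1/2}(L\|\zeta\|^2+m_1)^{1/2}\,.
$$

\emph{A leg, then a jump.} Let $D$ be the shift by $\pm q$ multiplied by $|q|\la y\ra$. We have $\min(\ka,\ka')\ge\la y\ra$ and $\max(\ka,\ka')\ge\frac12\la q\ra$. Hence $\|D\theta^{-1}\|+\|\theta^{-1}D\theta^{-1}\|\ls\de^{-2}$. By \eqref{dG}, the contribution is at most
$$
\frac{C(m_1+m_2)^{1/2}}{\sqrt N\de^2}\sum_pv_p\theta_p^2A_p(\zeta)\ls\Big(\frac L{N\de^2}\Big)^{1/2}(m_1+m_2)^{1/2}G_1^{1/2}\,.
$$

\emph{A jump, then a leg.} By \eqref{Jump}, the jump has kernel $O(|q|^2\theta\theta')$. The contribution is at most
$$
CN^{-1/2}m_1^{1/2}\sum_{|p|\ls1/\de}A_p(\Theta_1)\ls(N\de^3)^{-1/2}m_1^{1/2}m_2^{1/2}\,.
$$
Here we have used \eqref{O2} and $\sum_{|p|\ls1/\de}\theta_p^{-2}\ls\de^{-3}$.

\emph{Two jumps.} After division by $\theta_1\theta_1'\theta_2\theta_2'$, the kernel is bounded by a constant times
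$$
\frac{\one_{|q|\le1/\de}}{N\de^2}\,\frac{\la y_1\ra+\la y_2\ra}{\min(\ka_1,\ka_1')\,\ka_2\ka_2'}\ls\frac{\one_{|q|\le1/\de}}{N\de^2\la q\ra}\sum_{k_*\in\{k_1,k_1',k_2,k_2'\}}\frac1{\la k_*\ra}\,.
$$
The kernel $\one_{|q|\le1/\de}\la q\ra^{-1}\la k_*\ra^{-1}$ defines an operator of norm $O(1/\de)$. This follows from Young's inequality on the set $\la k_*\ra\ge1/\de$, and from a Hilbert--Schmidt bound on its complement. The contribution is $O(m_2/(N\de^3))$.

\subsection{Step 3: Conclusion.}

We add these bounds to \eqref{Kin} and absorb $G_1$. Since $m_1\ls\la\zeta,\Lambda\zeta\ra$ and $m_2\ls\la\zeta,\Lambda^2\zeta\ra$, we obtain
$$
\frac d{dt}\la\xi,F(\Lambda)\xi\ra\ls\la\xi,F'(\Lambda)(L+\Lambda+\alpha\Lambda^2)\xi\ra\,.
$$
For $u\ge0$, we have $\alpha u\le1+(N^{-\eps}u/L)^K\le1+N^{-2}E(u)$. Hence
$$
F'(u)(L+u+\alpha u^2)\le KF(u)\,\frac{1+\alpha u}{1+N^{-2}E(u)}\le2KF(u)\,.
$$
By Gronwall's lemma, $\la\xi,F(\Lambda)\xi\ra\ls N^{-2}$ on $[0,T]$. Since $\de^2\cN\le2\Lambda$, we conclude as in Section \ref{S-Coul}. This completes the proofs of Proposition \ref{P-Main} and of Theorem \ref{T-NH}.

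\section{Proof of Theorem \ref{T-NV}}

The estimate is trivial if $\de>\de_0$. Otherwise, apply Theorem \ref{T-NH} with $\eta=\eps$, and Theorem \ref{T-HV}. They give
$$
\|R_N^{\mathbf n}(t)-R(t)^{\otimes n}\|_1\ls\sqrt n\,N^{-1/6}\,,\qquad\|R(t)-A_\hbar[g(t)]^2\|_1\ls\de^2\,.
$$
The Husimi transform is a contraction from the trace class to $L^1$. It therefore remains to compare $f=g^2$ with
$$
\widetilde W_\hbar[A_\hbar[g]^2](z)=\big\|\Op^W_\hbar(g)|z\ra\big\|^2\,.
$$

Write $g(z)=\int\hat g(\omega)e^{i\omega\cdot z}d\omega$ and $\mathbf Z=(x,-i\hbar\nabla)$. Conjugation by the phase space translation of vector $z$ gives
$$
\big\|(\Op^W_\hbar(g)-g(z))|z\ra\big\|=\Big\|\int\hat g(\omega)e^{i\omega\cdot z}(e^{i\omega\cdot\mathbf Z}-1)|0\ra\,d\omega\Big\|\,.
$$
We have $\|(e^{i\omega\cdot\mathbf Z}-1)|0\ra\|^2\le\frac12\hbar|\omega|^2$. By Plancherel's theorem, the $L^2(dz)$ norm of the left-hand side is at most $\sqrt\hbar\,\|\nabla g\|_{L^2}$. The Cauchy--Schwarz inequality then yields
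$$
\big\|\widetilde W_\hbar[A_\hbar[g]^2]-f\big\|_{L^1}\ls\sqrt\hbar\le\de\,.
$$
Passing to $n$-fold tensor products costs a factor $n$. This proves the theorem.

\end{document}
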